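\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newenvironment{dem}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Fold}{\operatorname{Fold}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Ii}{{\mathcal I}}
\newcommand{\Jj}{{\mathcal J}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Rr}{{\mathcal R}}
\newcommand{\Ss}{{\mathcal S}}
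\newcommand{\Tt}{{\mathcal T}}
\newcommand{\Xx}{{\mathcal X}}
\newcommand{\fu}{{\mathsf u}}
\newcommand{\fv}{{\mathsf v}}
\newcommand{\fw}{{\mathsf w}}
\newcommand{\fs}{{\mathsf s}}
\newcommand{\bad}{{\mathfrak b}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{\bf Validity of the Semiclassical Propagator for Polynomially Long Times
in the Stadium and Other Planar Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small{\bf Abstract}: For the Bunimovich stadium, Sinai billiards, mushrooms and polygons, the Van Vleck-Gutzwiller sum over classical rays, with a vanishing fraction of the rays removed, is shown to approximate the Schr\"odinger propagator in mean square up to times $\hbar^{-\delta}$, far beyond the Ehrenfest time. For an arbitrary piecewise smooth table, the error is bounded by a purely classical quantity. Both results come from an $L^2$ estimate for long products of Fourier Integral Operators (FIOs) which assumes no hyperbolicity.}

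%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\Delta$ be the Dirichlet Laplacian of a bounded domain $\Omega\subset\R^2$, let $f$ be a cutoff in speed, and let $U_t(x,y)$ be the kernel of $f(\hbar\sqrt{-\Delta})e^{it\hbar\Delta/2}$. We study its semiclassical approximation, the Van Vleck-Gutzwiller sum \cite{Gutzwiller}
\begin{equation} \label{eq:VV}
U^{sc}_t(x,y):=\frac{1}{2\pi i\hbar t}\sum_\gamma w_\gamma\,\alpha_\gamma\,\ell_\gamma^{1/2}f(\ell_\gamma/t)\,e^{i\ell_\gamma^2/2\hbar t}
\end{equation}
where
\begin{itemize}
\item
$\gamma$ runs over the billiard rays from $y$ to $x$, with length $\ell_\gamma$ and $n_\gamma$ reflections,
\item
$\alpha_\gamma=(-1)^{n_\gamma}e^{-i\pi\nu_\gamma/2}|J(\ell_\gamma)|^{-1/2}$, where $J$ is the Jacobi field along $\gamma$ with $J(0)=0$, $J'(0)=1$, and $\nu_\gamma$ counts its zeros in $(0,\ell_\gamma)$,
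\item
$w_\gamma\in[0,1]$ is a weight that removes rays for which geometrical optics is not expected to hold, such as those passing very near a corner.
\end{itemize}
In a chaotic table, the number of terms and the sum of their moduli grow exponentially with $t$. A small relative error in each term therefore gives no information once $t$ exceeds a multiple of $\log(1/\hbar)$. Tomsovic and Heller \cite{TH91}, \cite{TH93} nevertheless found numerically that in the stadium the sum stays accurate much longer, and they argued that the true time of validity is a power of $1/\hbar$. The rigorous results known to us fall into two groups.

The first group concerns bounded or logarithmic times. Rousse and Swart \cite{RousseSwart} proved global $L^2$ bounds for FIOs with complex phase, which are superpositions of Gaussians and are insensitive to caustics, and used them to justify the Herman-Kluk propagator \cite{SwartRousse}. That approximation, like those by single wave packets, is known up to the Ehrenfest scale \cite{CombescureRobert}, \cite{HagedornJoye}, \cite{Robert}; for the Van Vleck formula see \cite{BilyRobert}. For hyperbolic dynamics, any fixed multiple of $\log(1/\hbar)$ can be reached by expanding each branch to high order \cite{Anantharaman}, \cite{Faure}. Recent work on logarithmic scales includes \cite{Moy}, \cite{Taboada} and the survey \cite{Nonnenmacher}.

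The second group goes further, for smooth and uniformly hyperbolic systems. Schubert \cite{Schubert} reached the time $\hbar^{-1/2}$ for horocyclic states on surfaces of constant negative curvature. Faure and Tsujii \cite{FaureTsujii} constructed a quantization of Anosov maps, close to the usual one, for which Gutzwiller's trace formula has a remainder that decays exponentially in time. Neither method applies to the stadium, which has caustics, diffraction, and orbits that stay parabolic for arbitrarily long times.

Our goal is to prove the phenomenon of Tomsovic and Heller in a class of systems containing the one where it was found. The assumptions are:
\begin{itemize}
\item
$\Omega$ is a {\it table}, that is, a bounded Lipschitz domain whose boundary consists of finitely many smooth compact arcs meeting only at their end points, called vertices,
\item
$\Omega$ satisfies Wojtkowski's condition (Definition~\ref{def:W}), as do the stadium, Sinai billiards, polygons and Bunimovich's mushrooms,
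\item
$f\neq0$ is supported in $[1,2]$ and is of Gevrey class $2$.
\end{itemize}
Rays are measured by $\d y\,\d\omega\,\d\ell$, where $\omega$ is the initial direction.

\medskip
\noindent{\bf Theorem} {\it
There is an absolute constant $\delta>0$ with the following property. Under these assumptions, let $w_\gamma$ be the weights of Definition~\ref{def:weights} with $R=L=\lfloor\hbar^{-10\delta}\rfloor$. If $\hbar$ is small enough and $1\leq T\leq\hbar^{-\delta}$, then $w_\gamma=1$ for all but a fraction $\hbar^\delta$ of the rays of length at most $4T$, and
\begin{equation*}
\frac1T\int_T^{2T}\Vert U_t-U^{sc}_t\Vert^2_{L^2(\Omega\times\Omega)}\,\d t\leq\hbar^\delta\,\Vert U_0\Vert^2_{L^2(\Omega\times\Omega)}.
\end{equation*}}

Note that $\Vert U_t\Vert=\Vert U_0\Vert$. The sum \eqref{eq:VV} contains no higher order corrections, and the weights are built from the classical flow and the two thresholds $R$, $L$ alone.

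This is a special case of Theorem~\ref{thm:prop}, which holds for {\it every} table. It bounds the error in terms of the measure of the set of {\it folds}, the points where a Jacobi field is much larger than at some earlier and some later time. That folds and diffraction, and not stretching, limit the approximation is the heuristic picture of \cite{BBTV}, \cite{STH}, \cite{TH93}. Theorem~\ref{thm:green} is the corresponding statement for the Green function at wave number $k$ with absorption as small as $k^{-\delta}$.

The analytic core is Theorem~\ref{thm:long}. We sum the contributions of the branches of a long curve at the points where they cross a transversal arc. A short piece of this arc had unit length at an earlier time. Hence an $L^2$ bound at earlier times forces square root cancellation in the sum over every short piece. The errors of the stationary phase method vary regularly from one branch to the next, so they inherit this cancellation, and their total is small enough to return the $L^2$ bound.

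Several ingredients have earlier sources. Kaplan \cite{Kaplan} argued heuristically, for Anosov maps without caustics, that semiclassical dynamics has a short memory. Testing along transversal curves is familiar from the theory of transfer operators \cite{BKL}. We use Gaussian superpositions along curves as in \cite{PaulUribe}, Bogomolny's boundary operator \cite{Bogomolny} and Wojtkowski's cones \cite{Wojtkowski}. Discarding some trajectories is common in computations \cite{Kay}.

The result has limits. The exponent $\delta$ is small and we do not compute it. The estimate is an average over $(t,x,y)$. We claim nothing about the sum without weights, and we do not estimate the measure of the folds outside Wojtkowski's class.

Section~\ref{s_classical} contains the classical dynamics and defines the weights. Section~\ref{s_fronts} introduces Gaussian superpositions and the action of one FIO on them. Section~\ref{s_long} treats long products, and Section~\ref{s_billiard} applies the result to billiards. The appendix deals with Gaussian integrals depending on parameters.

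Throughout, $L\geq2$ is a large parameter and powers of $L$ are regarded as harmless. We write $a\lesssim b$ for $a\leq CL^Ab$, $a\approx b$ for $a\lesssim b\lesssim a$, and $\Oo(b)$ for an object of norm $\lesssim b$. Thus $a\gtrsim1$ means that $a$ is at least a fixed negative power of $L$. The constants $C,c>0$ and the ordinary symbol $O$ are uniform in $L$. The semiclassical parameter $\eps$ is called {\it small} if $\eps\leq cL^{-A}$ for suitable $c$ and $A$. Scalar products are antilinear on the left, $\Op$ is the left $\eps$-quantization, $\Vert\cdot\Vert_{HS}$ is the Hilbert-Schmidt norm, and $\angle$ is the angle between two lines.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tame Classes, Canonical Transformations, Billiards} \label{s_classical}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Orbits with a Non-Shrinking Vector}

\begin{defn}[Tame class]
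A family of functions is {\bf tame} if its derivatives of each order, including zero, are uniformly $\Oo(1)$. A {\bf tame arc} is the graph, in an orthonormal frame, of a tame function on an interval of length $\approx1$.
\end{defn}

All statements below are quantitative. Each bound in a conclusion depends on finitely many bounds in the hypotheses, and its exponent $A$ depends only on their exponents.

We identify $T^*\R$ with $\C$ by $z=q+ip$. Let $K$ be a compact subset of a disc $|z|\lesssim1$, let $r\approx1$, and let $K_r$ be the closed $r$-neighbourhood of $K$. Let $\kappa:K_{2r}\to\C$ be an injective tame canonical transformation.

\begin{defn}[Non-shrinking vector]
An orbit $z_j=\kappa^jz_0$, $0\leq j\leq m$, is {\bf admissible} if $m\lesssim1$ and $z_j\in K_r$ for $j<m$. A non-zero vector $w_0$ is {\bf non-shrinking} along it if the vectors $w_j=D\kappa^jw_0$ satisfy $|w_j|\lesssim|w_l|$ for $j\leq l$.
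\end{defn}

No growth is required. We describe nearby orbits by a boundary value problem, following Shilnikov \cite{Shilnikov}.

\begin{lem} \label{lem:normal}
Let $w_0$ be non-shrinking along an admissible orbit, and let $v_j=D\kappa^jv_0$ satisfy $\angle(v_m,w_m)\gtrsim1$.
\begin{enumerate}[{\rm(i)}]
\item
For all $j$, $\angle(v_j,w_j)\gtrsim1$ and $|v_j||w_j|\approx|v_m||w_m|$.
\item
There are tame affine canonical coordinates $(\xi_j,\eta_j)$, centred at $z_j$ with axes along $w_j$ and $v_j$, and $\rho_0\approx1$, with the following property. For $|\xi|,|\eta|\leq\rho_0$, exactly one orbit $z_j(\xi,\eta)$ with coordinates bounded by $2\rho_0$ satisfies $\xi_m=\xi$ and $\eta_0=\eta$. It is tame in $(\xi,\eta)$, and
\begin{equation} \label{eq:cross}
\partial_\xi\xi_0=\partial_\eta\eta_m=\Lambda^{-1}\Theta(\xi,\eta)
\end{equation}
where $\Theta$ is tame, $\frac12\leq\Theta\leq2$, and $1\leq\Lambda\approx|w_m|/|w_0|$.
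\end{enumerate}
\end{lem}

\begin{dem}
The determinant $\omega=\det(w_j,v_j)$ is constant. Write $v_j=t_jw_j+\omega w_j^\perp/|w_j|^2$. Applying $D\kappa$ gives $|t_{j+1}-t_j|\lesssim|\omega|/(|w_j||w_{j+1}|)$, while $|t_m|\lesssim|\omega|/|w_m|^2$. Summing from $j$ to $m$ gives $|t_j|\lesssim|\omega|/|w_j|^2$, which is (i).

Put $\lambda_j=\max_{l\leq j}|w_l|$ and $\Lambda=\lambda_m/\lambda_0$, and use the bases $w_j/\lambda_j$, $\lambda_jv_j/\omega$. The $j$-th step becomes
\begin{equation*}
\xi_{j+1}=\frac{\lambda_{j+1}}{\lambda_j}\xi_j+X_j(\xi_j,\eta_j),\qquad\eta_{j+1}=\frac{\lambda_j}{\lambda_{j+1}}\eta_j+Y_j(\xi_j,\eta_j),
\end{equation*}
with $X_j,Y_j$ tame and vanishing to second order at $0$. The problem reads
\begin{equation*}
\xi_j=\frac{\lambda_j}{\lambda_m}\xi-\sum_{j\leq l<m}\frac{\lambda_j}{\lambda_{l+1}}X_l,\qquad\eta_j=\frac{\lambda_0}{\lambda_j}\eta+\sum_{l<j}\frac{\lambda_{l+1}}{\lambda_j}Y_l,
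\end{equation*}
and all the ratios here are at most $1$. Choose $\rho_0$ so that the first derivatives of $X_l,Y_l$ are at most $1/(100m)$ in the boxes of radius $2\rho_0$. The system is then a contraction in the supremum norm, and implicit differentiation shows that its solution is tame.

The slopes of the vectors $\partial_\xi z_j$ start from $0$. Each is obtained from the previous one by a M\"obius map which, on $[-1,1]$, increases the modulus by at most $1/(10m)$ and has derivative at most $1+1/(10m)$. So the slopes stay in $[-1,1]$ and are tame. Therefore $\partial_\xi\xi_{j+1}/\partial_\xi\xi_j$ is $\lambda_{j+1}/\lambda_j$ times a tame factor within $1/(10m)$ of $1$. Taking the product gives the formula for $\partial_\xi\xi_0$. The equality with $\partial_\eta\eta_m$ expresses $\d\xi_0\wedge\d\eta=\d\xi\wedge\d\eta_m$.
\end{dem}

\begin{cor} \label{cor:graph}
In the situation of Lemma~\ref{lem:normal}:
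\begin{enumerate}[{\rm(i)}]
\item
Let $\eta_0=F(\xi_0)$ be a tame graph extending a distance $\gtrsim1$ on both sides of $z_*=z_0(\xi_*,\eta_*)$. There is $\rho_1\approx1$ such that, if $|\xi_*|,|\eta_*|\leq\rho_1$, its image under $\kappa^m$ contains a tame graph over $|\xi|\leq\rho_1$ through $\kappa^mz_*$. On it the whole past orbit is tame in $\xi$, and
\begin{equation} \label{eq:graph}
\frac{\d\xi_0}{\d\xi}=\frac{\Lambda^{-1}\Theta}{1-F'\partial_\eta\xi_0},\qquad\frac{\d\eta_0}{\d\xi}=F'\frac{\d\xi_0}{\d\xi}.
\end{equation}
The same holds backward in time for a graph $\xi_m=F(\eta_m)$.
\item
If $|w_m|\lesssim|w_0|$, the maps $\kappa^j$, $j\leq m$, are defined and tame on a disc of radius $\gtrsim1$ about $z_0$.
\end{enumerate}
\end{cor}

\begin{dem}
For (i), solve $\eta=F(\xi_0(\xi,\eta))$, noting that $\partial_\eta\xi_0$ vanishes at the origin. In (ii) we have $\Lambda\approx1$, so $(\xi,\eta)\mapsto(\xi_0,\eta)$ has a tame inverse.
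\end{dem}

\subsection{The Billiard Map and its Folds}

Let $\Omega$ be a table, with at least one vertex marked on each boundary component. Parametrize $\partial\Omega$ by arclength as $\beta(s)$, with $\Omega$ on the left. A {\it chord} leaving $\beta(s)$ at the angle $\phi$ with the normal is the point $z=(s,\sin\phi)$ of a bounded set $M\subset T^*\R$. Its length is $\ell(z)$ and the next chord is $\kappa(z)$. We have $\kappa^*(p\,\d s)-p\,\d s=\d\ell$, and in terms of the end points $\partial_s\partial_{s'}\ell=\cos\phi\cos\phi'/\ell$. The measure $\d y\,\d\omega$ is the product of $\d z$ and length along the chord.

A tangent vector $v$ at $z$ defines a Jacobi field $J$, the normal displacement of the ray, with signs chosen to make it continuous. It is affine between reflections. At a reflection $J'$ jumps by $-2HJ/\cos\phi$, where $H$ is the curvature, positive on focusing arcs. Let $\Vert v\Vert$ be the Euclidean norm of $(J,J')$ at the midpoint of the chord, and write $v_j=D\kappa^jv$.

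\begin{defn}[Fold]
$\Fold(L,N)$ is the set of $z\in M$ that carry a vector $v$ with $\Vert v_{-j}\Vert<\Vert v\Vert/L$ and $\Vert v_l\Vert<\Vert v\Vert/L$ for some $1\leq j,l\leq N$.
\end{defn}

\begin{defn}[Wojtkowski's condition] \label{def:W}
To a reflection with $H>0$ attach the length $d=\cos\phi/H$, and to one with $H<0$ the length $d=0$. The table satisfies {\bf Wojtkowski's condition} if $d$ is bounded and, along every ray, any two reflections with $H\neq0$ are separated by a path length of at least $d+d'$.
\end{defn}

\begin{rem}
$ $
\begin{enumerate}[{\rm(i)}]
\item
The condition is empty if $H\leq0$, as for Sinai billiards and polygons.
\item
The stadium {\rm\cite{Bunimovich}} contains the full disc of each cap, so a chord with an end on a cap has length at least $2d$. Hence the condition holds.
\item
Consider a mushroom {\rm\cite{Mushroom}} with a semicircular cap centred at $0$ and a symmetric rectangular stem, a system with mixed phase space. The quantity $x\cdot\dot x$ grows at unit rate in flight, does not increase at flat walls, and goes from $-d$ to $d'$ between two visits to the arc. So the condition holds here too.
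\end{enumerate}
\end{rem}

\begin{lem} \label{lem:W}
Under Wojtkowski's condition, $|\Fold(L,N)|=0$ for all $N$ as soon as $L\geq C$.
\end{lem}

\begin{dem}
Around each focusing reflection, at time $t$, remove the interval $(t-d,t+d)$. These intervals are disjoint and contain no dispersing reflection. The matrices acting on $(J,J')$ for a free flight, a dispersing reflection and a removed interval are
\begin{equation*}
\begin{pmatrix}1&\tau\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\2|H|/\cos\phi&1\end{pmatrix},\qquad-\begin{pmatrix}1&0\\2/d&1\end{pmatrix}.
\end{equation*}
So on the remaining times $|J|+|J'|$ does not decrease forward from a time when $JJ'\geq0$, and does not decrease backward from a time when $JJ'\leq0$. Every removed time is joined to the nearest remaining one by a free flight of bounded length. Hence $\Vert v\Vert\leq C\max(\Vert v_{-j}\Vert,\Vert v_l\Vert)$ on every orbit defined for all times.
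\end{dem}

\subsection{The Weights}

Now let $\Omega$ be any table. Fix an integer $R$ with $R_0(\Omega)\leq R\leq L$, and set
\begin{equation*}
N=R^3,\qquad\bad=R^{-2/3}+|\Fold(L,N)|,\qquad\Omega'=\{x\in\Omega:\dist(x,\partial\Omega)>\bad^{1/2}\}.
\end{equation*}

The lines that are tangent to an arc or contain a vertex form finitely many curves of finite length in the space of lines. Let $M_R$ be the set of chords whose line is at distance more than $1/R$ from these curves. Such a line meets $\partial\Omega$ with $\cos\phi\geq c/R$, at points that are $c/R$ away from the vertices and from each other, and that move tamely with the line. Hence $\kappa$ and $\ell$ are tame on $M_R$, $\ell\geq c/R$ there, and $M_{2R}$ contains a neighbourhood of $M_R$ of size $\gtrsim1$. The excluded lines have measure $O(1/R)$, and a line carries $O(1/a)$ chords with $\cos\phi>a$. So $|M\setminus M_R|\leq C(a^2+1/(aR))$, which is $CR^{-2/3}$ for $a=R^{-1/3}$.

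Remove from $M_R$ every $z$ for which there are $v\neq0$ and $1\leq j,l\leq N$ with
\begin{equation} \label{eq:badfold}
\kappa^mz\in M_R,\quad\Vert v_m\Vert\leq\Vert v\Vert\quad(-j\leq m\leq l),\qquad\Vert v_{-j}\Vert,\Vert v_l\Vert\leq\frac{\Vert v\Vert}{2L}.
\end{equation}
The remaining chords are called {\it good} and form a set $\Gg$, invariant under reversal. Looking at the index where $\Vert v_j\Vert$ is largest, we see that along consecutive good chords $z_0,\ldots,z_n$ with $n\leq N$,
\begin{equation} \label{eq:max}
\Vert v_j\Vert\leq2L\max(\Vert v_0\Vert,\Vert v_n\Vert).
\end{equation}

A point $(y,\omega)\in\Omega\times S^1$ lies on a chord $z_0$ and determines the {\it source vector} $v_0$, for which $(J,J')=(0,1)$ at $y$. Let $\Gg_0$ be the set of $(y,\omega)$ such that $\dist(y,\partial\Omega)>1/R$, $z_0$ is good, and
\begin{equation} \label{eq:source}
\Vert v_n\Vert>R^{-2}\quad\text{whenever $n\leq N$ and $z_0,\ldots,z_n$ are good.}
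\end{equation}
By \eqref{eq:max}, such source vectors are non-shrinking along good chords.

Let $r=L^{-A_0}$. Define $\chi$ by mollifying at scale $r$ the indicator function of the points at distance more than $4r$ from the complement of $\Gg$. Define $\chi_0$ from $\Gg_0$ in the same way. Both are tame with values in $[0,1]$, and $K=\supp\chi$ satisfies $K_{2r}\subset\Gg$.

\begin{lem} \label{lem:loss}
If the absolute constant $A_0$ is large enough, the sets $\{\chi\neq1\}\subset M$ and $\{\chi_0\neq1\}\subset\Omega\times S^1$ have measure at most $C\bad$.
\end{lem}

\begin{dem}
In \eqref{eq:badfold} take $j$ and $l$ minimal. Then all $\Vert v_m\Vert\approx\Vert v\Vert$, and Corollary~\ref{cor:graph}(ii) shows that a disc of radius $\gtrsim1$ about $z$ lies in $\Fold(L,N)$. Hence $\{\chi\neq1\}\subset(M\setminus M_{R/2})\cup\Fold(L,N)$.

For $\chi_0$, only \eqref{eq:source} needs a further argument. If it fails, take $n$ minimal. By \eqref{eq:max}, $\Vert v_j\Vert\approx1$ for $j\leq n$, so $\Vert v_n\Vert\leq2R^{-2}$ on a ball of radius $\gtrsim1$ about $(y,\omega)$. The Wronskian of the source vectors at two points of a chord is the distance between them, and it is conserved. So for each $n$ the last inequality holds on a part of each chord of length at most $4R^{-4}$. The total measure is $O(NR^{-4})=O(1/R)$.
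\end{dem}

Finally we remove the caustics of weakly expanded rays. Let ${\rm Conj}(y)$ be the set of zeros of the Jacobi field of a source $(y,\omega)\in\Gg_0$ on a chord $z_n$, where $1\leq n\leq N$, the chords $z_0,\ldots,z_n$ are good, and $\Vert v_n\Vert\leq R^3$. By Corollary~\ref{cor:graph}(ii), such a zero is a tame function of $(y,\omega)$ on a ball of radius $\gtrsim1$. Cover $\Omega$ by a grid of squares $Y$ of side $\sigma$, and let $Z_Y$ be the $\sigma$-neighbourhood of $\bigcup_{y\in Y}{\rm Conj}(y)$. Cutting $S^1$ into arcs of length $\sigma$, we cover $Z_Y$ by $\Oo(1/\sigma)$ discs of radius $\Oo(\sigma)$. Thus, with bounds independent of $\sigma$,
\begin{equation} \label{eq:Z}
|Z_Y|\lesssim\sigma,\qquad\sum_Y(|Z_Y||Y|)^{3/4}\lesssim\sigma^{1/4}.
\end{equation}
Put $Z=\bigcup_YZ_Y\times Y$. We take $\sigma=L^{-A_1}$, with $A_1$ absolute and so large that the quantities $\Oo(\sigma^{1/4})$ derived below from \eqref{eq:Z} are at most $1/R$.

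\begin{defn}[Weights] \label{def:weights}
Let $\gamma$ leave $y$ in the direction $\omega$, follow the chords $z_0,\ldots,z_n$, and reach $x$ in the direction $\omega'$. If $n\leq N$ and $(x,y)\in(\Omega'\times\Omega')\setminus Z$, its {\bf weight} is
\begin{equation*}
w_\gamma=\chi_0(y,\omega)\,\chi(z_1)\cdots\chi(z_n)\,\chi_0(x,-\omega').
\end{equation*}
Otherwise $w_\gamma=0$. Rays of weight zero are omitted from all sums.
\end{defn}

\begin{lem} \label{lem:fraction}
For $T\geq1$, the rays with $w_\gamma\neq1$ form a fraction at most $CT\bad^{1/2}$ of those of length at most $4T$.
\end{lem}

\begin{dem}
By invariance of the measure, the mean number of reflections in a set $W\subset M$ is $O(T|W|)$. So $\chi$ and the bound $n\leq N$ cost $O(T\bad+T/N)$, while $\chi_0$ and $\Omega'$ cost $O(\bad^{1/2})$. For $Y\subset\R^2$ let $\ell_Y(z)$ be the length of the part of the chord $z$ in $Y$. Then
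\begin{equation*}
\int_M\ell_Y^2\,\d z\leq2\iint_{Y\times Y}\frac{\d x\,\d x'}{|x-x'|}\leq C|Y|^{3/2}.
\end{equation*}
The rays from $Y$ to $Z_Y$ with $n$ reflections have measure $\int\ell_Y\cdot(\ell_{Z_Y}\circ\kappa^n)$. By the Cauchy-Schwarz inequality and \eqref{eq:Z}, the sum over $Y$ and $n\leq N$ is $\Oo(\sigma^{1/4})$.
\end{dem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gaussian Superpositions and FIOs} \label{s_fronts}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the coherent states of \cite{RousseSwart},
\begin{equation*}
g_z(x)=(\pi\eps)^{-1/4}e^{\frac i\eps p(x-q)-\frac{(x-q)^2}{2\eps}},\qquad\langle g_z|g_{z'}\rangle=e^{\frac i{2\eps}(p+p')(q-q')-\frac{|z-z'|^2}{4\eps}}.
\end{equation*}

\begin{defn}[Front]
A {\bf front} $\fw=(\Gamma,\theta,a)$ consists of an injectively immersed curve $\Gamma$, possibly disconnected, a primitive $\theta$ of $p\,\d q$ on $\Gamma$, and an amplitude $a\in C_c^\infty(\Gamma)$. It is {\bf tame} if $\Gamma$ is a tame arc in a disc $|z|\lesssim1$ and $a$ is tame and supported at distance $\gtrsim1$ from its ends. The {\bf state} of $\fw$ is
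\begin{equation*}
\Psi(\fw)=(4\pi\eps)^{-1/4}\int_\Gamma a\,e^{i\theta/\eps}g_z\,|\d z|.
\end{equation*}
If $\fv=(V,\tilde\theta,b)$ is a second front, and $e$, $\tilde e$ are unit tangents to $\Gamma$, $V$, the {\bf crossing sum} is
\begin{equation*}
[\fv,\fw]=\sum_{V\cap\Gamma}\overline b\,a\,e^{i(\theta-\tilde\theta)/\eps}\,\Cc(\tilde e,e),\qquad\Cc(\tilde e,e)=\big(1-(e/\tilde e)^2\big)^{-1/2},
\end{equation*}
with the principal root, provided the crossings in the supports are transversal.
\end{defn}

The next lemma is proved in the appendix.

\begin{lem} \label{lem:laplace}
Let $\fv$ and $\fw$ be tame fronts.
\begin{enumerate}[{\rm(i)}]
\item
$\Vert\Psi(\fw)\Vert\lesssim1$. If $\Gamma$ is a tame graph $p=\theta'(q)$, then $\Psi(\fw)=a(1-i\theta'')^{1/2}e^{i\theta/\eps}+\Oo(\eps)$ in $L^2(\R)$.
\item
Suppose that the arcs cross at $z_*$, with $|y-z|\gtrsim|y-z_*|+|z-z_*|$ for $y\in V$ and $z\in\Gamma$, as is the case for short arcs meeting at an angle $\gtrsim1$. Then
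\begin{equation*}
(4\pi\eps)^{-1/2}\langle\Psi(\fv)|\Psi(\fw)\rangle=[\fv,\fw]+\eps\,e^{i(\theta-\tilde\theta)(z_*)/\eps}\,\Rr(\fv,\fw)
\end{equation*}
with $\Rr=\Oo(1)$. If the arcs and amplitudes depend tamely on parameters, so does $\Rr$.
\end{enumerate}
\end{lem}

Let $\kappa$ again be a general injective tame canonical transformation on $K_{2r}$. Fix a tame action $S$, with $\d S=\kappa^*(p\,\d q)-p\,\d q$, and a tame symbol $u$ with $|u|\leq1$ and $\supp u\subset K$. Assume that a continuous root $\sqrt{\partial_z\kappa}$ is given; this is the Herman-Kluk prefactor. For a unit vector $e$, the number $\mu=D\kappa(z)e/e$ equals $\partial_z\kappa+\partial_{\bar z}\kappa\,\bar e/e$. Since $|\partial_{\bar z}\kappa|<|\partial_z\kappa|$, we may set
\begin{equation*}
\Jj(z,e)=|\mu|^{-1}\sqrt{\partial_z\kappa}\,(\mu/\partial_z\kappa)^{1/2}
\end{equation*}
with the principal root. It is tame and $\Jj^2=1/\overline\mu$.

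\begin{defn}[Transport]
The front $\Tt\fw$ lies on $\kappa\Gamma$, with phase $\theta+S$ and amplitude $u\Jj a$, both taken at the preimage. The front $\Tt^*\fv$ lies on $\kappa^{-1}V$, with phase $\tilde\theta\circ\kappa-S$ and amplitude $\overline u\Jj^{-1}b\circ\kappa$. In each case $\Jj$ is evaluated on the tangent to the curve.
\end{defn}

If $e_1,\tilde e_1$ are the directions of $D\kappa\,e$ and $D\kappa\,\tilde e$, then
\begin{equation} \label{eq:cov}
\overline{\Jj(z,\tilde e)}\,\Jj(z,e)\,\Cc(\tilde e_1,e_1)=\Cc(\tilde e,e),\qquad\text{hence}\qquad[\fv,\Tt\fw]=[\Tt^*\fv,\fw].
\end{equation}
Indeed, $\Cc(\tilde e,e)^2=\bar e\tilde e/(2i\det(e,\tilde e))$, so the squares of the two sides agree because $\det D\kappa=1$. The left side does not depend on the sign of $\sqrt{\partial_z\kappa}$ and is continuous in $D\kappa$. The signs therefore agree because $SL_2(\R)$ is connected.

\begin{defn}[Quantization] \label{def:quant}
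An operator $\Ii$ on $L^2(\R)$ {\bf quantizes} $(\kappa,u)$ if
\begin{enumerate}[{\rm(i)}]
\item
$\Vert\Ii\Vert\leq1+\Oo(\eps)$,
\item
$\Ii^*\Psi(\fv)=\Psi(\Tt^*\fv)+\Oo(\eps)$ for every tame front $\fv$,
\item
$\Ii=\varphi(\eps D_x)\varphi(x)\Ii+\Oo(\eps)$, where $\varphi$ is a tame cutoff, with support of size $\Oo(1)$, equal to $1$ within distance $1$ of both projections of $\kappa K$.
\end{enumerate}
\end{defn}

\begin{prop} \label{prop:FIO}
Write $\kappa(q,p)=(q',p')$. Suppose that $(q,p)\mapsto(q,q')$ is injective and that $B=\partial_pq'$ has constant sign, with $|B|\gtrsim1$. For a suitable root $\sqrt{\partial_z\kappa}$, the FIO $\Ii$ with kernel $(2\pi i\eps B)^{-1/2}u\,e^{iS/\eps}$, a function of $(q',q)$, quantizes $(\kappa,u)$. Moreover
\begin{equation} \label{eq:II}
\Ii^*\Ii=\Op(|u|^2)+\Oo(\eps),\qquad\Ii\Ii^*=\Op(|u|^2\circ\kappa^{-1})+\Oo(\eps).
\end{equation}
\end{prop}

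\begin{dem}
This is the usual calculus for a single FIO \cite{Zworski}. The constants in the method of stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Hormander} are polynomial in finitely many derivatives of the data and in the inverse of the gradient or Hessian, so for tame data they are $\Oo(1)$. This gives \eqref{eq:II} and (iii), and (i) follows from the sharp G\aa rding inequality.

For (ii), cut $\fv$ into $\Oo(1)$ short arcs. Each arc and its preimage is a tame graph over $q$ or over $p$. Apply Lemma~\ref{lem:laplace}(i), after a Fourier transform if necessary, and then stationary phase. Up to $\Oo(\eps)$ we obtain the state of a front with the curve and phase of $\Tt^*\fv$, and with amplitude $\overline u\,b\circ\kappa$ times a factor depending only on $D\kappa$ and the tangent line. To find it, take $\kappa$ linear, so that $\Ii$ is metaplectic. The rotation $z\mapsto e^{it}z$ multiplies the amplitude of a line by $\pm e^{it/2}$, a dilation by $\lambda$ along the line multiplies it by $\pm\lambda^{-1/2}$, and a shear fixing the line multiplies it by $\pm1$. So the factor is $\pm\Jj^{-1}$. The sets $\{\pm B>0\}$ in $SL_2(\R)$ are contractible, so a continuous root of $\partial_z\kappa$ exists on them and can be chosen to make the sign $+$.
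\end{dem}

The next lemma says that a strongly expanded front remembers only one number about its past. In the setting of Corollary~\ref{cor:graph}(i), let $\fu$ be a tame front on the graph of $F$. Denote by $\fu^\sharp$ the arc $|\xi|\leq\rho_1$ of $\Tt^m\fu$, with its amplitude divided by the product of the factors $\Jj$ along the orbit of $z_*$. It will always be cut off near its centre before a state is formed.

\begin{lem} \label{lem:memory}
The graph function and amplitude of $\fu^\sharp$ are tame. Let $\fs$ be the straight line $\eta_0=\eta_*$ with amplitude $1$. Then $\fs^\sharp$ is tame in $(\xi,\xi_*,\eta_*)$. Up to $\Lambda^{-1}$ times tame functions, $\fu^\sharp$ has the graph function of $\fs^\sharp$, and $a_\fu(z_*)$ times its amplitude.
\end{lem}

\begin{dem}
With a dot for $\d/\d\xi$ along the curve, the amplitude of $\fu^\sharp$ is
\begin{equation*}
a_\fu(z_0)\prod_{j<m}u(z_j)\cdot\overline{\left(\frac{\dot z_0(\xi)}{\dot z_0(\xi_*)}\,\frac{\dot z_m(\xi_*)}{\dot z_m(\xi)}\right)^{1/2}},
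\end{equation*}
where the root equals $1$ at $\xi_*$. The product has $\Oo(1)$ tame factors bounded by $1$, so it is tame in $(\xi,\eta)$. The factor $\Lambda^{-1}$ of \eqref{eq:graph} cancels in the first ratio. By \eqref{eq:graph} and \eqref{eq:cross}, the functions $\eta$, $z_0$, $F'(\xi_0)$ and $\partial_\eta\xi_0$ are constant along the curve up to $\Lambda^{-1}$ times tame functions. Freezing them at $\xi_*$ turns the first ratio into $\Theta(\xi,\eta_*)/\Theta(\xi_*,\eta_*)$ and gives the formula for $\fs^\sharp$.
\end{dem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Long Products of FIOs} \label{s_long}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Statement}

Let $\fw$ be a tame front whose arc extends a distance $2r$ beyond $\supp a$. Let $\Gamma_0$ be the part of the arc within $r$ of $\supp a$, and set
\begin{equation*}
\Gamma_{n+1}=\kappa(\Gamma_n\cap K_r),\qquad\fw_n=\Tt^n\fw,\qquad\Psi_n=\Psi(\fw_n).
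\end{equation*}
The curve $\Gamma_n$ may be exponentially long. A tame front $\fv=(V,\tilde\theta,b)$ is {\it transversal at time $n$} if
\begin{equation} \label{eq:transv}
|y-z|+\angle(T_yV,T_z\Gamma_n)\gtrsim1\qquad\text{for all }y\in\supp b,\ z\in\Gamma_n.
\end{equation}

\begin{thm} \label{thm:long}
Let $\Ii$ quantize $(\kappa,u)$ and let $N\lesssim1$. Assume that the tangent vectors of $\Gamma_0$ are uniformly non-shrinking along admissible orbits of length at most $N$. Then, for small $\eps$ and $n\leq N$,
\begin{equation} \label{eq:long1}
\Vert\Ii^n\Psi_0-\Psi_n\Vert\lesssim\eps^{1/2},
\end{equation}
and every $\fv$ that is transversal at time $n$ satisfies
\begin{equation} \label{eq:long2}
\langle\Psi(\fv)|\Psi_n\rangle=(4\pi\eps)^{1/2}[\fv,\fw_n]+\Oo(\eps).
\end{equation}
\end{thm}

\begin{rem}
One may take $L$, and hence $N$, to be a power of $1/\eps$. Different orbits may be elliptic, parabolic or hyperbolic.
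\end{rem}

We keep these hypotheses until the end of the section. The proof needs two intermediate results.

\begin{lem} \label{lem:parallel}
For $j\leq N$ and $z,z'\in\Gamma_j$, $\angle(T_z\Gamma_j,T_{z'}\Gamma_j)\lesssim|z-z'|^{1/2}$.
\end{lem}

\begin{dem}
By Corollary~\ref{cor:graph}(i), the image of the initial arc contains tame arcs extending a distance $\gtrsim1$ on both sides of $z$ and of $z'$. Their curvature is $\Oo(1)$, so a larger angle would make them cross transversally. This is impossible because $\kappa^j$ is injective.
\end{dem}

\begin{prop} \label{prop:key}
Let $\Mm=1+\max_{j\leq N}\Vert\Psi_j\Vert$. Then \eqref{eq:long2} holds with the error $\Oo(\eps\Mm)$.
\end{prop}

\subsection{Square Root Cancellation}

This subsection proves Proposition~\ref{prop:key}. Decreasing $r$, we may assume that $V$ extends $2r$ beyond $\supp b$ and that \eqref{eq:transv} holds there. Let $\Xx$ be the finite set of points of $V\cap\Gamma_n$ within $r$ of $\supp b$. For $y\in V$ write $y_j=\kappa^{j-n}y$ when this is defined. These points form a curve $V_j$, and we call {\it $j$-length} the metric that its arclength induces on $V$.

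Apply Lemma~\ref{lem:normal} and Corollary~\ref{cor:graph}(i) along the orbit of a point of $\Xx$, with $w_j$ tangent to $\Gamma_j$ and $v_j$ tangent to $V_j$. The two curves meet at an angle $\gtrsim1$ at every time $j$. On an arc of $j$-radius $\gtrsim1$ about the point, $V_j$ is tame, and the points $y_m$, $m\geq j$, are tame functions of $j$-length. So is the density of ordinary length, after division by its value at the centre.

Fix $\rho\approx1$. Bounds written $\Oo(\rho)$ have constants independent of $\rho$, and $\rho$ is chosen to make them all much smaller than $r/(n+2)$ and than the radii $\rho_1$ that occur. Other bounds may depend on $\rho$.

For each $j\leq n$, choose a maximal subset of $\Xx$ that is $\rho$-separated in $j$-length. The arcs $P\subset V$ of $j$-radius $2\rho$ about its points $y_P$ are the {\it pieces of level $j$}. They have bounded overlap. There are functions $\phi_P\in C_c^\infty(P)$, tame in $j$-length, whose sum is $1$ within $j$-distance $\rho/2$ of $\Xx$. Write $|P|$ for the ordinary length of $P$. We say that a point is {\it near} $P$ if its $j$-distance to $y_P$ is $\Oo(\rho)$. The preceding paragraph gives the following facts.
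\begin{enumerate}[(a)]
\item
A piece $P'$ of level $l\leq j$ with one point near $P$ lies entirely near $P$. Then $|P'|/|P|\approx\Lambda^{-1}$, where $\Lambda$ belongs to the orbit of $y_{P'}$ from time $l$ to time $j$. Summing over all such pieces and all levels, $\sum|P'|\lesssim|P|$.
\item
A piece meets $\Oo(1)$ pieces of the adjacent levels, and their lengths are $\approx$ its own.
\item
A piece of level $0$ contains only one point of $\Xx$, because $\Gamma_0$ lies on a single tame arc.
\end{enumerate}
We also need to know how far a piece is from the region that matters. The {\it depth} of a piece $P$ of level $j$ is the largest of the numbers $\dist(y_P,\supp b)$ and $\dist((y_P)_m,K)$, $j\leq m<n$.

For $y\in\Xx$, let $c(y)$ be the term of $[\fv,\fw_n]$ at $y$ with all the factors $\overline b$, $a$ and $u$ left out. For a function $h$ on $V$ define
\begin{equation*}
\mu_j(h)=\sum_{y\in\Xx}c(y)\,a(y_0)\,u(y_0)\cdots u(y_{j-1})\,h(y).
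\end{equation*}
Thus $[\fv,\fw_n]=\mu_n(\overline b)$ and $\mu_j(h)=\mu_{j-1}(u(y_{j-1})h)$.

On and near a piece $P$ of level $j$, the function
\begin{equation*}
\tau_P=|P|^{-1/2}\prod_{j\leq m<n}\overline{\Jj(y_m,TV_m)}^{\,-1}
\end{equation*}
is tame in $j$-length and has modulus $\approx1$. For $h$ supported in $P$, let $\fv_h$ be the front on $V_j$ with the transported phase and the amplitude $\overline{h\tau_P}$. If $P$ has depth at most $r/2$, every crossing of $\fv_h$ with the support of $\fw_j$ comes from $\Xx$, and \eqref{eq:cov} gives
\begin{equation} \label{eq:mu}
\mu_j(h)=|P|^{1/2}[\fv_h,\fw_j].
\end{equation}
In the same way, $|c(y_P)|\approx|P|^{1/2}$ for every piece of level $0$.

Let $Q(d)$ be the least constant such that
\begin{equation} \label{eq:Q}
|\mu_j(h)|\leq Q(d)\,|P|^{1/2}\Vert h\Vert_{C^1}
\end{equation}
for all $j$, all pieces $P$ of level $j$ and depth at most $d$, and all $h\in C_c^1(P)$, the norm being taken in $j$-length. The length of $\Gamma_n$, the cardinality of $\Xx$ and the numbers $|P|^{-1}$ are at most $(CL^A)^{n+1}$. This gives the crude bound
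\begin{equation} \label{eq:crude}
\sum_{y\in\Xx}|c(y)|+Q(r)\leq(CL^A)^{n+1}.
\end{equation}

\begin{lem} \label{lem:remainder}
Let $P$ have level $j$ and depth at most $d\leq r/2$. If $h\in C_c^\infty(P)$ is tame in $j$-length, then
\begin{equation*}
\big|(4\pi\eps)^{-1/2}\langle\Psi(\fv_h)|\Psi_j\rangle-[\fv_h,\fw_j]\big|\lesssim\eps\big(1+Q(d+\Oo(\rho))\big).
\end{equation*}
\end{lem}

\begin{dem}
{\it Localization.} Let $\vartheta$ be a tame cutoff on $\C$, equal to $1$ within $4\rho$ of $(y_P)_j$ and supported within $5\rho$. The part $(1-\vartheta)\fw_j$ contributes at most $\eps^{-1}(CL^A)^{n+1}e^{-\rho^2/\eps}$, which is $\Oo(\eps)$ for small $\eps$.

By Lemma~\ref{lem:parallel}, the arc through any point of the support of $\vartheta\fw_j$ is almost parallel to $\Gamma_j$ at $(y_P)_j$. It therefore crosses the tame arc of $V_j$ once, transversally, at a point $y_j$ with $y$ near $P$. The orbit of $y_j$ is within $\Oo(\rho)$ of the supports of $a$ and $u$ in the past, and within $\Oo(\rho)$ of the orbit of $y_P$ in the future. Hence $y\in\Xx$.

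For a tame front $\fu$ crossing $V_j$ transversally at $y_j$, put
\begin{equation*}
\Ff(y,\fu)=\frac{\Rr(\fv_h,\vartheta\fu)}{\tau_P(y)\,\Cc(TV_j,T\fu)},
\end{equation*}
with $\Rr$ from Lemma~\ref{lem:laplace}. This is linear in the amplitude of $\fu$ and tame in parameters. It vanishes unless $y$ is near $P$, and we extend it by zero. By \eqref{eq:cov}, the difference to be estimated is
\begin{equation*}
\eps|P|^{-1/2}\Sigma+\Oo(\eps),\qquad\Sigma=\sum_{y\in\Xx}c(y)\Ff(y,\fw^\sharp),
\end{equation*}
where $\sharp$ is taken along the orbit of $y$, from time $0$ to time $j$. We must show that $|\Sigma|\lesssim(1+Q)|P|^{1/2}$, where $Q=Q(d+\Oo(\rho))$.

{\it Approximation with finite memory.} Let $P'$ be a piece of level $l\leq j$ near $P$, and use the coordinates of Lemma~\ref{lem:normal} along the orbit of $y_{P'}$ from $l$ to $j$. For $y\in P'$ let $\fs_y$ be the straight line of Lemma~\ref{lem:memory} through $y_l$, and set
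\begin{equation*}
h_{P'}(y)=\Ff(y,\fs_y^\sharp).
\end{equation*}
This is tame in $l$-length. For the other pieces set $h_{P'}=0$. If $\fu$ is any tame front crossing $V_l$ at $y_l$ at an angle $\gtrsim1$, then
\begin{equation} \label{eq:memory}
\Ff(y,\fu^\sharp)=a_\fu(y_l)\,h_{P'}(y)+\Oo(|P'|/|P|).
\end{equation}
To see this, interpolate linearly between the two graphs and amplitudes of Lemma~\ref{lem:memory}. This is a tame family through $y_j$ whose parameter runs over $[0,\Lambda^{-1}]$, and (a) applies.

Take first $l=0$ and $\fu=\fw$. With $\Sigma_l=\sum\mu_l(\phi_{P'}h_{P'})$, summed over level $l$, we get
\begin{equation*}
|\Sigma-\Sigma_0|\lesssim\sum|P'|^{3/2}/|P|\lesssim|P|^{1/2}.
\end{equation*}
Next let $P''$ have level $l-1$ and let $y\in P'\cap P''$. Take for $\fu$ the normalized image, after one step, of the straight line that defines $h_{P''}(y)$. Its amplitude at $y_l$ is $u(y_{l-1})$. So by \eqref{eq:memory} the function
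\begin{equation*}
\psi_{P'P''}=\phi_{P'}\phi_{P''}\big(h_{P''}-u(y_{l-1})h_{P'}\big)
\end{equation*}
is $\Oo(|P''|/|P|)$. It is also tame in $(l-1)$-length. The inequality $\Vert\psi'\Vert_\infty^2\leq2\Vert\psi\Vert_\infty\Vert\psi''\Vert_\infty$ then bounds its $C^1$ norm by $\Oo((|P''|/|P|)^{1/2})$.

If $\psi_{P'P''}\not\equiv0$, the factors $u$ that it contains do not vanish identically. Hence the orbit of $y_{P''}$ is within $\Oo(\rho)$ of $K$ at the times $l-1,\ldots,j-1$, and it follows that of $y_P$ afterwards. So $P''$ has depth at most $d+\Oo(\rho)$.

{\it Summation.} We have $\Sigma_{l-1}-\Sigma_l=\sum\mu_{l-1}(\psi_{P'P''})$. By \eqref{eq:Q}, (a) and (b),
\begin{equation*}
\sum_{l=1}^j|\Sigma_{l-1}-\Sigma_l|\lesssim Q\sum_{P''}|P''|^{1/2}\Big(\frac{|P''|}{|P|}\Big)^{1/2}\lesssim Q|P|^{1/2}.
\end{equation*}
Finally $|\Sigma_j|\lesssim Q|P|^{1/2}$ by \eqref{eq:Q}, since it has $\Oo(1)$ terms.
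\end{dem}

\begin{lem} \label{lem:close}
For $d\leq r/4$, $Q(d)\lesssim\eps^{-1/2}\Mm+\eps\,Q(d+\Oo(\rho))$.
\end{lem}

\begin{dem}
Call the right side $Q'$. By \eqref{eq:mu}, Lemma~\ref{lem:remainder} and the Cauchy-Schwarz inequality,
\begin{equation} \label{eq:tamebound}
|\mu_l(\psi)|\lesssim Q'|P'|^{1/2}
\end{equation}
for every {\it tame} $\psi$ supported in a piece $P'$ of level $l$ and depth at most $d+\Oo(\rho)$. It remains to pass from tame functions to $C^1$ functions.

Let $P$ have level $j$ and depth at most $d$, and let $h\in C^1_c(P)$ have norm $1$. Put $h_l=\sum h(y_{P'})\phi_{P'}$, summed over level $l$. By (c), $h=h_0$ on $\Xx$. Hence
\begin{equation*}
\mu_j(h)=\mu_j(h_j)+\sum_{l=1}^j\sum_{P',P''}\big(h(y_{P''})-h(y_{P'})\big)\,\mu_{l-1}\Big(\phi_{P'}\phi_{P''}\prod_{m=l-1}^{j-1}u(y_m)\Big),
\end{equation*}
where $P'$ and $P''$ are overlapping pieces of levels $l$ and $l-1$. The arguments of $\mu_{l-1}$ are tame, with bounds independent of $h$. In a non-zero term, $P''$ is near $P$ and has depth at most $d+\Oo(\rho)$, and
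\begin{equation*}
|h(y_{P''})-h(y_{P'})|\lesssim|P''|/|P|\lesssim(|P''|/|P|)^{1/2}.
\end{equation*}
By \eqref{eq:tamebound}, (a) and (b), the double sum is $\Oo(Q'|P|^{1/2})$. So is the first term.
\end{dem}

\noindent{\bf Proof of Proposition~\ref{prop:key}:}
Apply Lemma~\ref{lem:close} $n+1$ times, starting from a depth $\Oo(\rho)$. The depth stays below $r/4$. Each application gains a factor $\Oo(\eps)$, and for small $\eps$ their product absorbs \eqref{eq:crude}. Therefore $Q(\Oo(\rho))\lesssim\eps^{-1/2}\Mm$.

Now split $b$ with the functions $\phi_P$ of level $n$. Each of the $\Oo(1)$ non-zero parts $\phi_Pb$ lies in a piece of depth at most $2\rho$. By Lemma~\ref{lem:remainder} it contributes an error $\Oo(\eps^{1/2}\cdot\eps\cdot\eps^{-1/2}\Mm)$ to \eqref{eq:long2}. The rest of $b$ is supported $\rho/2$ away from $\Xx$. By \eqref{eq:transv} it is then at distance $\gtrsim1$ from the support of $\fw_n$, and its contribution is exponentially small.
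\hfill$\Box$

\subsection{The $L^2$ Bound}

\noindent{\bf Proof of Theorem~\ref{thm:long}:}
Let $\psi=\Psi_n-\Ii\Psi_{n-1}$. If $\fv$ is transversal at time $n$, then $\Tt^*\fv$ is a sum of $\Oo(1)$ tame fronts that are transversal at time $n-1$. Apply Proposition~\ref{prop:key} at both times. The crossing sums agree by \eqref{eq:cov}, so Definition~\ref{def:quant}(ii) gives
\begin{equation} \label{eq:test}
|\langle\Psi(\fv)|\psi\rangle|\lesssim\eps\Mm.
\end{equation}
By Definition~\ref{def:quant}(iii) and the Gaussian decay of $g_z$, we have $\psi=\varphi(\eps D_x)\varphi(x)\psi+\Oo(\eps\Mm)$. Split this operator into $\Oo(1)$ terms $\varphi_2(\eps D_x)\varphi_1(x)$, with tame cutoffs, corresponding to small squares. By Lemma~\ref{lem:parallel}, in each square either all horizontal segments or all vertical segments are transversal at time $n$.

In the first case, \eqref{eq:test} and Lemma~\ref{lem:laplace}(i) give
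\begin{equation*}
\Big|\int e^{-ipx/\eps}\varphi_1(x)\psi(x)\,\d x\Big|\lesssim\eps\Mm\qquad\text{for }p\in\supp\varphi_2,
\end{equation*}
so $\Vert\varphi_2(\eps D_x)\varphi_1\psi\Vert\lesssim\eps^{1/2}\Mm$ by Plancherel's formula. The second case is the same after a Fourier transform, because the two cutoffs commute up to $\Oo(\eps)$. Thus $\Vert\psi\Vert\lesssim\eps^{1/2}\Mm$.

Since $\Vert\Ii^j\Vert\leq2$ for $j\leq N$, summing over the steps gives $\Vert\Ii^n\Psi_0-\Psi_n\Vert\lesssim\eps^{1/2}\Mm$. In particular $\Mm\lesssim1+\eps^{1/2}\Mm$. As $\Mm$ is finite and $\eps$ is small, $\Mm\lesssim1$, and both assertions follow.
\hfill$\Box$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Green Functions and Propagators of Billiards} \label{s_billiard}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Statements}

For $\zeta=k+i/T$, let $G_\zeta(x,y)$ be the kernel of $(-\Delta-\zeta^2)^{-1}$, and put
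\begin{equation*}
G^{sc}_\zeta(x,y)=\frac{e^{i\pi/4}}{\sqrt{8\pi\zeta}}\sum_\gamma w_\gamma\,\alpha_\gamma\,e^{i\zeta\ell_\gamma}.
\end{equation*}
In the next two theorems $\Omega$ is an arbitrary table, $R_0(\Omega)\leq R\leq L$, $1\leq T\leq R$, and $A$ is an absolute constant. Recall that $\bad=R^{-2/3}+|\Fold(L,R^3)|$.

\begin{thm} \label{thm:green}
If $k\geq L^A$, then $\Vert G_\zeta-G^{sc}_\zeta\Vert^2_{L^2(\Omega'\times\Omega')}\leq CT^3\bad^{1/2}k^{-1}$.
\end{thm}

\begin{thm} \label{thm:prop}
Let $f\neq0$ be of Gevrey class $2$ and supported in $[1,2]$. If $\hbar\leq L^{-A}$ and $\hbar$ is small enough in terms of $\Omega$ and $f$, then
\begin{equation*}
\frac1T\int_T^{2T}\Vert U_t-U^{sc}_t\Vert^2_{L^2(\Omega\times\Omega)}\,\d t\leq CT^2\bad^{1/2}\,\Vert U_0\Vert^2_{L^2(\Omega\times\Omega)}.
\end{equation*}
\end{thm}

\begin{rem}
$ $
\begin{enumerate}[{\rm(i)}]
\item
In Theorem~\ref{thm:green}, $k^{-1}$ is the order of the squared norm of the direct wave alone.
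\item
If $|\Fold(L,N)|\leq CN^aL^{-b}$ for some $a,b>0$, one can take $L$ to be a power of $R$, and both approximations hold for polynomially large $T$.
\item
The theorem of the introduction follows with $\delta=1/(10A)$. Indeed $\bad=R^{-2/3}$ by Lemma~\ref{lem:W}, so $T^2\bad^{1/2}\leq C\hbar^{4\delta/3}$, and Lemma~\ref{lem:fraction} bounds the fraction of rays affected by the weights.
\end{enumerate}
\end{rem}

\subsection{Reduction to the Boundary}

Put $\eps=1/k$. In this subsection and the next, powers of $L$ are allowed only in terms that also gain a power of $\eps$. We first record a stability estimate.

\begin{lem} \label{lem:rellich}
If $v\in H^1(\Omega)$ and $\Delta v\in L^2(\Omega)$, then
\begin{equation*}
\Vert v\Vert_{L^2(\Omega)}\leq CT\big(k^{-1}\Vert(\Delta+\zeta^2)v\Vert_{L^2(\Omega)}+\Vert v\Vert_{L^2(\partial\Omega)}\big).
\end{equation*}
\end{lem}

\begin{dem}
Let $w=(-\Delta-\zeta^2)^{-1}g$ with $\Vert g\Vert=1$. Since $\Im\zeta^2=2k/T$, we have $k\Vert w\Vert+\Vert\nabla w\Vert\leq CT$ and $\Vert(\Delta+k^2)w\Vert\leq C$. Choose a smooth vector field $X$ with $X\cdot\mathbf n\geq1$ on $\partial\Omega$, where $\mathbf n$ is the outer normal. Rellich's identity, valid in Lipschitz domains for $w\in H^1_0$ with $\Delta w\in L^2$ \cite[Chapter 5]{Necas}, gives
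\begin{equation*}
\int_{\partial\Omega}(X\cdot\mathbf n)|\partial_{\mathbf n}w|^2=2\Re\int_\Omega(X\cdot\nabla\overline w)\Delta w+O(\Vert\nabla w\Vert^2).
\end{equation*}
As $2\Re\int(X\cdot\nabla\overline w)w=-\int|w|^2\,{\rm div}X$, the right side is $O(T^2)$. Green's formula for $v$ and $w$ concludes the proof.
\end{dem}

Let $\Ii$ be Bogomolny's operator, with kernel
\begin{equation*}
\Ii(s',s)=-\Big(\frac k{2\pi i}\Big)^{1/2}\Big(\frac{\cos\phi\cos\phi'}{\ell}\Big)^{1/2}\chi(z)\,e^{i\zeta\ell},
\end{equation*}
where $z$ is the chord from $\beta(s)$ to $\beta(s')$. Here and below, a kernel is zero when the chord does not exist. By Proposition~\ref{prop:FIO}, $\Ii$ quantizes the billiard map with a symbol $u$ equal to $\chi e^{-\ell/T}$ times a constant of modulus one. Since $\ell\geq c/R$ on $K$, \eqref{eq:II} gives $\Vert\Ii\Vert\leq1-cR^{-2}$, and so
\begin{equation} \label{eq:decay}
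\Vert\Ii^N\Vert\leq e^{-cR}.
\end{equation}

The free Green function $G^0=\frac i4H_0^{(1)}(\zeta|x-y|)$ is bounded by $C(k|x-y|)^{-1/2}$. For $|x-y|\gtrsim1$ it equals
\begin{equation*}
G^{as}(x,y)=e^{i\pi/4}(8\pi k|x-y|)^{-1/2}e^{i\zeta|x-y|}
\end{equation*}
up to a relative error which is $\eps$ times a tame function. Define
\begin{align*}
f_y(s)&=-(\cos\phi)^{1/2}\chi_0(y,\omega)\,G^{as}(\beta(s),y),\\
e(x,s)&=-2ik(\cos\phi)^{1/2}\chi(z)\,G^{as}(x,\beta(s)).
\end{align*}
In the first formula the ray from $(y,\omega)$ first hits the boundary at $\beta(s)$. In the second, $z$ is the chord from $\beta(s)$ through $x$. In both, $\phi$ is the angle at $\beta(s)$. Let $\Nn$ be the quantization of a tame symbol, supported in $M$, which equals $(\cos\phi)^{-1/2}$ near $M_R\cup\kappa M_R$ and lies between $0$ and $\min((\cos\phi)^{-1/2},CR^{1/2})$.

\begin{lem} \label{lem:ext}
There is an operator $E:L^2(\R)\to H^1(\Omega)$ such that, in $L^2$ operator norms,
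\begin{equation*}
(\Delta+\zeta^2)E=\Oo(\eps),\qquad E|_{\partial\Omega}=\Nn(\Op(\chi)-\Ii)+\Oo(\eps).
\end{equation*}
For $x\in\Omega'$, its kernel is $e(x,\cdot)+\Oo(\eps^{1/2})$ in $L^2(\R)$.
\end{lem}

\begin{dem}
We localize the single layer potential; compare \cite{HassellZelditch}. Write $\chi=\sum_m\chi^{(m)}$ with $\Oo(1)$ tame terms of small support. The chords in $\supp\chi^{(m)}$ lie in a thin tube, a component of the intersection of $\Omega$ with a strip, which meets $\partial\Omega$ in two short transversal arcs. Let $\vartheta_m$ be a tame cutoff to this tube, equal to $1$ within a distance $\gtrsim1$ of these chords. Set
\begin{equation*}
Eg(x)=-2ik\sum_m\vartheta_m(x)\int G^0(x,\beta(s))\,\big[\Op(\chi^{(m)}\sqrt{\cos\phi})g\big](s)\,\d s.
\end{equation*}
The phase $|x-\beta(s)|+sp$ is stationary in $s$ only if $x$ lies on the half-line determined by $(s,p)$ or on its mirror image in the tangent. The mirror image leaves the strip while still outside $\Omega$. So there is no stationary point for $x\in\supp\nabla\vartheta_m$, and integration by parts proves the first assertion.

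At distance $\gtrsim1$ from the departure arc we may replace $G^0$ by $G^{as}$, and stationary phase in $(s,p)$ gives the kernel $e$ with a relative error $\Oo(\eps)$. On the arrival arc this kernel is $-(\cos\phi')^{-1/2}\Ii(s',s)$, and the error is $\eps$ times an FIO with tame amplitude. On the departure arc, with $d$ the signed distance between the two points,
\begin{equation*}
G^0(\beta(s'),\beta(s))=\frac i{4\pi}\int_\R e^{ikpd}\big((\zeta/k)^2-p^2\big)^{-1/2}\d p,\qquad d=(s'-s)(1+O(|s'-s|^2)).
\end{equation*}
The values of $p$ near $\pm1$ and beyond are non-stationary on the range of the pseudodifferential cutoff. So $-2ikG^0$ acts there as a pseudodifferential operator with principal symbol $1/\cos\phi$, which gives the term $\Nn\Op(\chi)$.
\end{dem}

Let $\Ss:L^2(\Omega)\to L^2(\R)$ have the kernel $f_y(s)$, and put
\begin{equation*}
W=\sum_{n=0}^{N-1}\Ii^n\Ss,\qquad\Dd=(1-\Ii^*\Ii)^{1/2},\qquad\Dd_*=(1-\Ii\Ii^*)^{1/2}.
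\end{equation*}
Since $\cos\phi\,\d s=|\beta(s)-y|\,\d\omega$, we have $\Vert f_y\Vert\leq Ck^{-1/2}$. The next lemma bounds the total flux that is absorbed. It is essential that it contains no power of $N$.

\begin{lem} \label{lem:flux}
$\Vert\Ss\Vert\leq C/k$ and $\Vert\Dd W\Vert\leq CT^{1/2}/k$.
\end{lem}

\begin{dem}
The kernel of $\Ss\Ss^*$ has the phase $|\beta(s)-y|-|\beta(s')-y|$, which is non-stationary in $y$ away from the diagonal. Near the diagonal, write it as $(s-s')p$ and use $p$ and $|\beta(s)-y|$ as coordinates for $y$. This gives
\begin{equation*}
4k^2\Ss\Ss^*=\Op(\varsigma)+\Oo(\eps),\qquad\varsigma(z)=\int\chi_0^2\,e^{-2|\beta(s)-y|/T}\,|\d y|,
\end{equation*}
where the integral is along the chord $\kappa^{-1}z$. Now $\varsigma\leq\ell\circ\kappa^{-1}\leq CT(1-|u|^2\circ\kappa^{-1})$. The sharp G\aa rding inequality, \eqref{eq:II} and the bound $\Dd_*^2\geq cR^{-2}$ give $\Vert\Ss\Vert\leq C/k$ and $\Vert\Dd_*^{-1}\Ss\Vert\leq CT^{1/2}/k$.

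Since $\Ii^*\Dd_*=\Dd\Ii^*$, the map $(F,g)\mapsto(\Ii F+\Dd_*g,\Dd F-\Ii^*g)$ is an isometry; it is the standard dilation of a contraction. If $F=\Ii F+\Dd_*g$, it follows that $\Vert\Dd F-\Ii^*g\Vert=\Vert g\Vert$. Hence $\Vert\Dd(1-\Ii)^{-1}\Dd_*\Vert\leq2$. It remains to write $W=(1-\Ii)^{-1}(1-\Ii^N)\Ss$ and use \eqref{eq:decay}.
\end{dem}

\subsection{The Green Function}

\noindent{\bf Proof of Theorem~\ref{thm:green}:}
Call an error {\it acceptable} if its $L^2$ norm is at most $CT^{3/2}\bad^{1/4}k^{-1/2}$. Errors $\Oo(\eps)$ are acceptable.

{\it The parametrix.} Let $y\in\Omega'$. Let $\varrho$ be a radial cutoff about $y$ at scale $\bad^{1/2}$, equal to $1$ near $y$ and supported in $\Omega$. With $\omega$ the direction of $x-y$, set
\begin{equation*}
G^{dir}(x,y)=G^0(x,y)\big(\varrho+(1-\varrho)\chi_0(y,\omega)\big)
\end{equation*}
if $x$ is visible from $y$, and $G^{dir}=0$ otherwise. The amplitude is tame, because $\chi_0$ vanishes near the edges of shadows. Up to $\Oo(k^{-1/2})$, the residual $(\Delta+\zeta^2)G^{dir}+\delta_y$ equals $2(1-\chi_0)\nabla\varrho\cdot\nabla G^0$. By Lemma~\ref{lem:loss}, its squared norm over $\Omega\times\Omega'$ is at most $Ck\bad^{1/2}$. The boundary value of $G^{dir}$ is $-\Nn f_y+\Oo(\eps^{3/2})$.

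By Lemma~\ref{lem:ext}, the boundary value of $G^{dir}+EW$ is, up to $\Oo(\eps)$, the kernel of
\begin{equation*}
\Nn(\Op(\chi)-1)W-\Nn\Ii^N\Ss.
\end{equation*}
The second term has Hilbert-Schmidt norm at most $CR^{1/2}e^{-cR}k^{-1/2}$. For the first, we use $\Dd^{-2}=\Op((1-|u|^2)^{-1})+\Oo(\eps)$ and $(1-\chi)^2\leq1-|u|^2$:
\begin{equation*}
\Vert\Nn(\Op(\chi)-1)\Dd^{-1}\Vert_{HS}^2\leq\frac k{2\pi}\int_{M\cap\{\chi\neq1\}}\frac{\d z}{\cos\phi}+\Oo(1)\leq Ck\bad^{1/2}.
\end{equation*}
We multiply by $\Vert\Dd W\Vert^2$ and apply Lemma~\ref{lem:rellich} for each $y$. It follows that $G_\zeta-G^{dir}-EW$ is acceptable.

{\it The final cutoff.} Let $E_1$ have the kernel $e_1(x,s)=e(x,s)\chi_0(x,-\omega')$, where $\omega'$ is the direction of the chord. Let $E_2$ have the kernel $e-e_1$, with $x\in\Omega'$. Since $|e|^2\d s\leq\frac k{2\pi}\d\omega'$ and $1-|u|^2\geq c\ell/T$,
\begin{equation*}
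\Vert E_2\Dd^{-1}\Vert_{HS}^2\leq CkT\int_{\{\chi_0\neq1\}}\frac{\d x\,\d\omega}{\ell}+\Oo(1)\leq CkT\bad^{1/2}.
\end{equation*}
For the last step, split the integral at $\ell=\bad^{1/2}$. A chord shorter than $a$ has $\cos\phi\leq Ca$ or starts within $Ca$ of a vertex, so these chords have measure $O(a)$. By Lemma~\ref{lem:flux}, $E_2W$ is acceptable.

Polar coordinates about $x$ show that $G^{dir}$ differs from the direct term of $G^{sc}_\zeta$ by an acceptable error outside $Z$. On $Z$, its squared norm is at most $Ck^{-1}\max|Z_Y|^{1/2}$. So it remains to compare $E_1W$ with the reflected terms of $G^{sc}_\zeta$.

{\it The set $Z$.} The first two $s$-derivatives of $|x-\beta(s)|$ are $-\sin\phi$ and $\cos^2\phi/|x-\beta(s)|-H\cos\phi$, and they determine $x$ tamely. Van der Corput's lemma therefore bounds the kernel of $E_1E_1^*$ by $\Oo(k^{1/2}|x-x'|^{-1/2})$, and likewise that of $k^2\Ss^*\Ss$. In the Schatten norm of order four (compare \cite{FrankSabin}),
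\begin{equation*}
\Vert1_{Z_Y}E_1\Vert_4^4\lesssim k|Z_Y|^{3/2},\qquad\Vert\Ss1_Y\Vert_4^4\lesssim k^{-3}|Y|^{3/2}.
\end{equation*}
By H\"older's inequality and \eqref{eq:Z}, the kernel of $E_1W$ has squared norm $\Oo(\sigma^{1/4})k^{-1}$ on $Z$. This is acceptable, and $G^{sc}_\zeta$ vanishes there.

{\it The sum over rays.} By Lemma~\ref{lem:laplace}(i), $k^{1/2}f_y$ and $k^{-1/2}\overline{e_1(x,\cdot)}$ are, up to $\Oo(\eps)$, sums of $\Oo(1)$ states of tame fronts $\fw$ and $\fv$. The former lie on the curve of chords $z_1$ issued from $y$, the latter on the curve of chords through $x$. After decreasing $r$, each $\fw$ satisfies the hypothesis of Theorem~\ref{thm:long}, by \eqref{eq:max} and \eqref{eq:source}.

If $(x,y)\notin Z$ and $1\leq n\leq N$, then $\fv$ is transversal at time $n-1$. Indeed, suppose that the left side of \eqref{eq:transv} takes a very small value $\tau$. Then the chord $z_n$ is good, and the Jacobi field of the source vanishes on it at a point $x'$ with $|x-x'|\lesssim\tau$ and $(x',-\omega')\in\Gg_0$. Condition \eqref{eq:source} for the reversed ray gives $\Vert v_n\Vert\leq CR^2\Vert v_0\Vert\leq R^3$. Thus $x'\in{\rm Conj}(y)$, and so $\tau\gtrsim\sigma$.

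The computation of Lemma~\ref{lem:flux} also gives $\Vert E_1\Vert\leq C$. By \eqref{eq:long1}, we may therefore replace $\Ii^{n-1}f_y$ by $k^{-1/2}\sum_\fw\Psi(\fw_{n-1})$, with an error $\Oo(\eps)$ in $L^2(\d x)$. By \eqref{eq:long2}, the resulting function of $x$ is
\begin{equation*}
(4\pi\eps)^{1/2}\sum_{\fv,\fw}[\fv,\fw_{n-1}]+\Oo(\eps).
\end{equation*}
The crossings are the rays from $y$ to $x$ with $n$ reflections. Each contributes $k^{-1/2}w_\gamma e^{i\zeta\ell_\gamma}$ times a constant depending only on the geometry of the ray.

To identify this constant, fix the ray, localize every step near it, and let $k\to\infty$. By Proposition~\ref{prop:FIO} and Lemma~\ref{lem:laplace}, the contribution is then the leading term of the $n$-fold integral $E_1\Ii^{n-1}f_y(x)$. If $\ell_0,\ldots,\ell_n$ are the lengths of the segments, its integrand is
\begin{equation*}
(-1)^n\Big(\frac k{2\pi i}\Big)^{n/2}\frac{e^{i\pi/4}}{\sqrt{8\pi k}}\,\frac{\prod_{j=1}^n\cos\phi_j}{\prod_{j=0}^n\ell_j^{1/2}}\,e^{i\zeta\sum\ell_j}
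\end{equation*}
times the cutoffs. In the variables $J_j=\pm\cos\phi_j\,\delta s_j$, the Hessian of $\sum\ell_j$ is
\begin{equation*}
\sum_{j=0}^n\frac{(J_{j+1}-J_j)^2}{\ell_j}-\sum_{j=1}^n\frac{2H_j}{\cos\phi_j}J_j^2,\qquad J_0=J_{n+1}=0.
\end{equation*}
By the recursion for tridiagonal determinants and Sturm's theorem, its determinant is $J(\ell_\gamma)/\prod\ell_j$ and its index is $\nu_\gamma$. Stationary phase gives $e^{i\pi/4}(8\pi k)^{-1/2}w_\gamma\alpha_\gamma e^{i\zeta\ell_\gamma}$. Replacing $k^{-1/2}$ by $\zeta^{-1/2}$ multiplies the whole sum by $1+O(\eps)$, and there are only $N\lesssim1$ values of $n$. This completes the proof.
\hfill$\Box$

\subsection{The Propagator}

\noindent{\bf Proof of Theorem~\ref{thm:prop}:}
By Weyl's law, $\Vert U_0\Vert^2\geq c\hbar^{-2}$. The Dirichlet heat kernel is dominated by the free one, so
\begin{equation*}
\int_\Omega|U_t(x,y)|^2\d y\leq Ce^{\hbar^2\Delta}(x,x)\leq C\hbar^{-2}.
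\end{equation*}
Hence the complement of $\Omega'\times\Omega'$, where $U^{sc}_t=0$, contributes at most $C\bad^{1/2}\hbar^{-2}$. From now on we work on $\Omega'\times\Omega'$.

Let $\psi_t(\ell)=(2\pi i\hbar t)^{-1}\ell^{1/2}f(\ell/t)e^{i\ell^2/2\hbar t}$ and $\hat\psi_t(\zeta)=\int\psi_t(\ell)e^{-i\zeta\ell}\d\ell$. Fourier inversion on the line $\zeta=k+i/T$ gives
\begin{equation} \label{eq:inversion}
U^{sc}_t=e^{-i\pi/4}\int_\R(2\zeta/\pi)^{1/2}\,\hat\psi_t(\zeta)\,G^{sc}_\zeta\,\d k.
\end{equation}
Completing the square, for $\tau=0$ or $\tau=1/T$,
\begin{equation*}
\hat\psi_t(k+i\tau)=(2\pi i\hbar)^{-1/2}e^{-it\hbar k^2/2}\,b_t(\hbar k),\qquad b_t=e^{\frac{i\hbar}{2t}\partial_v^2}\big(v^{1/2}f(v)e^{\tau tv}\big).
\end{equation*}
For $T\leq t\leq2T$, the function $b_t$, its derivatives in $v$ and $T\partial_tb_t$ are uniformly bounded. Outside $[1/2,3]$, non-stationary phase with a Gevrey amplitude gives $|b_t(v)|\leq C\exp(-c\sqrt{(1+|v|)/\hbar})$. On the other hand, \eqref{eq:crude} bounds the $L^2$ norm of $\sum w_\gamma|\alpha_\gamma|$ by $\exp(\Oo(1))$. So if $A$ is large, we may insert in \eqref{eq:inversion}, with an error $O(1)$, a smooth factor $\vartheta(\hbar k)$ that equals $1$ on $[1/2,3]$ and is supported in $[1/4,4]$.

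We next replace $G^{sc}_\zeta$ by $G_\zeta$. Write $b_t=b_T+\int_T^t\partial_{t'}b_{t'}\,\d t'$ and apply Plancherel's formula in the variable $\hbar k^2/2$, whose derivative is comparable to $1$. The squared norm of the error, integrated over $[T,2T]$, is at most
\begin{equation*}
C\hbar^{-2}\int_{1/(4\hbar)}^{4/\hbar}\Vert G_\zeta-G^{sc}_\zeta\Vert^2\,\d k\leq CT^3\bad^{1/2}\hbar^{-2}
\end{equation*}
by Theorem~\ref{thm:green}. After division by $T$, this is the required bound.

What remains is the kernel of $F_t(\sqrt{-\Delta})$, where
\begin{equation*}
F_t(\lambda)=e^{-i\pi/4}\int\vartheta(\hbar k)\,(2\zeta/\pi)^{1/2}\,\frac{\hat\psi_t(\zeta)}{\lambda^2-\zeta^2}\,\d k.
\end{equation*}
The phase $t\hbar k^2/2$ is non-stationary, so $F_t(\lambda)=O(\hbar^\infty)(1+\lambda^2)^{-1}$ if $\hbar\lambda\notin[1/8,8]$. Otherwise, for the same reason, we may replace $\zeta^{1/2}/(\lambda^2-\zeta^2)$ by its polar part $1/(2\lambda^{1/2}(\lambda-\zeta))$. We then remove $\vartheta$ and use $\int\hat\psi_t(\zeta)(\lambda-\zeta)^{-1}\d k=2\pi i\hat\psi_t(\lambda)$. This gives
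\begin{equation*}
F_t(\lambda)=(2\pi i/\lambda)^{1/2}\hat\psi_t(\lambda)+O(\hbar^\infty)=f(\hbar\lambda)e^{-it\hbar\lambda^2/2}+O(\hbar).
\end{equation*}
By Weyl's law, the kernel of $F_t(\sqrt{-\Delta})$ differs from $U_t$ by $O(1)$ in $L^2$, which is negligible.
\hfill$\Box$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Appendix: Gaussian Integrals with Parameters}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $g$ and $\psi$ be tame functions of $s$, in a box containing $0$ in $\R^d$, and of some parameters. Suppose that $g$ has compact support in $s$, that $\psi(0)=0$ and $\d\psi(0)=0$, and that $\Re\psi(s)\gtrsim|s|^2$. With $\tau=\sqrt\eps$,
\begin{equation*}
\eps^{-d/2}\int g(s)e^{-\psi(s)/\eps}\d s=\int g(\tau s)e^{-\psi(\tau s)/\tau^2}\d s=:I(\tau).
\end{equation*}
The exponent equals $\int_0^1(1-t)\psi''(t\tau s)[s,s]\,\d t$. Its real part is $\gtrsim|s|^2$, and its derivatives in $\tau$ and in the parameters grow polynomially in $s$. So $I$ is tame in $\tau\in[-1,1]$ and in the parameters. It is even in $\tau$, hence $(I(\tau)-I(0))/\tau^2$ is tame too.

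For Lemma~\ref{lem:laplace}(ii), let $s,s'$ be the arclengths measured from $z_*$, and factor out $e^{i(\theta-\tilde\theta)(z_*)/\eps}$. The formula for $\langle g_y|g_z\rangle$ gives $\Re\psi=|y-z|^2/4$. Since the phases are primitives of $p\,\d q$, the linear part of $\psi$ vanishes, and its quadratic part is
\begin{equation*}
\tfrac14(s^2+s'^2)-\tfrac12(e/\tilde e)\,ss'.
\end{equation*}
Therefore $I(0)=4\pi\,\overline b(z_*)a(z_*)\,\Cc(\tilde e,e)$, as claimed.

In Lemma~\ref{lem:laplace}(i), the bound on the norm follows from $|\langle g_z|g_{z'}\rangle|=e^{-|z-z'|^2/4\eps}$. For a graph, take $s=q-x$ with $x$ as the parameter. The quadratic part of $\psi$ is $\frac12(1+i\theta'')s^2$ and $|\d z|=|1+i\theta''|\,\d q$, which gives the factor $(1-i\theta'')^{1/2}$. Away from the support of $a$ the state has Gaussian decay.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
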